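\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bk}{\mathbf k}
\newcommand{\Hs}{H_{\rm s}}
\newcommand{\mm}{\mathsf m}
\newcommand{\sH}{\mathsf H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\lmin}{\lambda_{\min}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\newsec}[1]{\stepcounter{section}\subsection*{\arabic{section}. #1}}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
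\renewcommand{\theproposition}{A.\arabic{proposition}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\title{Sharp exponents for separatrix splitting\\ near multiple resonances
\footnotetext{AMS subject classification 70H08, 37J40}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a convex real-analytic Hamiltonian $H_0+\eps H_1$ near a resonance of
multiplicity $1+m$, $m\geq0$, with a Diophantine vector $\omega\in\R^n$ of
remaining frequencies. Along any transverse homoclinic orbit of the averaged
system, the splitting of the whiskers of the invariant $n$-torus is described by
a function on $\T^n$ whose $k$th Fourier coefficient is at most
$e^{-(1-o(1))N(k)}$, where
$$N(k)=\rho\,|k\cdot\omega|/\sqrt\eps+\sigma|k|$$
and $\rho,\sigma$ are explicit analyticity widths. We prove that this exponent is
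attained. For almost every perturbation and all sufficiently small $\eps$, the
torus has transverse homoclinic orbits whose $n$ small splitting angles equal
$e^{-(1+o(1))E_j}$, where $E_1,\ldots,E_n$ are the successive minima of the norm
$N$ on $\Z^n$. No small parameter other than $\eps$ is used.
\end{abstract}

\newsec{Introduction and main results}

This paper determines, on the logarithmic scale, the size of the separatrix
splitting near a resonance of any multiplicity in a typical analytic
near-integrable system. Exponentially small upper bounds are known in
considerable generality. The lower bounds in the literature concern simple
resonances, and with several fast frequencies they concern special models.

Consider the Hamiltonian
\begin{equation}\label{ham}
H=H_0(p)+\eps H_1(p,q),\qquad p=(\iota,y)\in\R^n\times\R^d,\quad
q=(\varphi,x)\in\T^n\times\T^d,
\end{equation}
where $n\geq1$, $d=1+m\geq1$ and $\T=\R/2\pi\Z$. Suppose that $H_0$ is
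real-analytic, $Q=D^2H_0(0)$ is positive definite, and $DH_0(0)=(\omega,0)$ with
\begin{equation}\label{dio}
|k\cdot\omega|\geq c_\omega|k|^{-\tau},\qquad k\in\Z^n\setminus\{0\}.
\end{equation}
We use the $\ell^1$ norm for wave vectors such as $k$, and the sup-norm for
imaginary parts. Write $Q$ in blocks according to $p=(\iota,y)$, and set
$$K=Q_{22},\qquad B=Q_{12}K^{-1},\qquad A=Q_{11}-BQ_{21}.$$
The linear canonical change $I=\iota$, $y\to y+B^T\iota$, $\phi=\varphi-Bx$
splits the quadratic part of $H_0$ into
$\frac12AI\cdot I+\frac12Ky\cdot y$. We measure analyticity in these variables.
Namely, $H_1$ is real for real arguments, and is bounded and holomorphic on
$\{|p|<r_0\}\times\cD$, where
\begin{equation}\label{tube}
\cD=\{q:\ |\Im(\varphi-Bx)|<\sigma,\ |\Im x|<\sigma_x\}.
\end{equation}
Every real-analytic $H_1$ has this property for some $r_0,\sigma,\sigma_x>0$.

Let $U(x)$ be the $\varphi$-average of $H_1(0,\varphi,x)$. After scaling, the slow
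motion is governed by the natural system
$$\Hs(y,x)=\tfrac12Ky\cdot y+U(x).$$

\begin{assumption}\label{ass}
The potential $U$ has a non-degenerate local maximum at $x=0$, with $U(0)=0$. The
equilibrium $O=(0,0)$ of $\Hs$ has a homoclinic orbit
$\gamma(t)=(y_\gamma(t),x_\gamma(t))$ which is transverse: every bounded solution
of the variational equation along $\gamma$ is a multiple of $\dot\gamma$.
\end{assumption}

Up to a translation in $x$ and an additive constant, this holds for almost every
$U$; see Proposition \ref{generic}.

Our starting point is the work of Rudnev and Ten \cite{RT}. They took for $\Hs$ a
toroidal pendulum, weakly coupled to $n$ rotators, and for $\gamma$ an explicit
planar orbit. They assumed that the characteristic exponent along $\gamma$ exceeds
the other exponents and is not resonant with them. They obtained a splitting
function on $\T^n$ with Fourier coefficients $O(e^{-\rho|k\cdot\omega|-\sigma|k|})$,
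suggested that such a bound should extend to the general system (\ref{ham}), and
left lower bounds aside.

For $m=0$, estimates of this form were proved by Sauzin \cite{Sa} and by Lochak,
Marco and Sauzin \cite{LMS}. For arbitrary $m$, normal forms show that at least
$n$ splitting angles are exponentially small \cite{LMS,Bou}, and Pronin and
Treschev \cite{PT} obtained sharp constants for the remainder of the averaging
procedure. The role of the best approximations of $\omega$ was pointed out by
Lochak \cite{Lo}.

With one fast frequency and $m=0$, precise asymptotic formulas are available for
wide classes of systems; see \cite{BFGS,GS} and the recent paper \cite{Gu}. With
several fast frequencies, lower bounds are known for a pendulum with a
perturbation of a particular form, multiplied by a sufficiently high power of
$\eps$. They cover the golden mean \cite{DGJS,DG04}, ratios of constant type
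\cite{DGG1}, quadratic ratios \cite{DGG2}, and complex cubic vectors in $\R^3$
\cite{DGG3}. The papers \cite{DG04,DGG2} also treat transversality. We know of no
earlier result giving the size of the splitting for all Diophantine vectors, for
$n\geq4$ fast frequencies, or for $m\geq1$.

To state our results, let
\begin{equation}\label{rho}
M(b)=\sup_{|\Im t|\leq b}|\Im x_\gamma(t)|,\qquad
\rho=\sup\{b:\ \gamma\mbox{ is holomorphic in }|\Im t|\leq b,\ M(b)<\sigma_x\}.
\end{equation}
For the standard pendulum $\sin\rho=\tanh(\sigma_x/2)$, so $\rho\to\pi/2$ as
$\sigma_x\to\infty$. Define the norm
\begin{equation}\label{norm}
N(k)=\rho\,\frac{|k\cdot\omega|}{\sqrt\eps}+\sigma|k|.
\end{equation}
Let $E_1\leq\ldots\leq E_n$ be its successive minima. That is, $E_j=E_j(\eps)$ is
the least $E$ such that $\{N\leq E\}$ contains $j$ linearly independent integer
vectors.

Distances and angles are measured in the coordinates $(p/\sqrt\eps,q)$. A
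homoclinic orbit of $H$ {\em follows} $\gamma$ if its slow component stays
$O(\sqrt\eps)$-close to $\gamma$. At its point over $\gamma(0)$, the tangent planes
of the stable and unstable whiskers form $n+1+m$ principal angles. One of them is
zero, because of the direction of the flow. We discard it, and denote the $n$
smallest remaining angles by
$$\vartheta_1\geq\ldots\geq\vartheta_n.$$
The orbit is transverse in its energy level exactly when $\vartheta_n>0$.

The first theorem holds for every perturbation.

\begin{theorem}\label{upper}
Under Assumption \ref{ass}, take any positive $\rho'<\rho$ and $\sigma'<\sigma$.
For all sufficiently small $\eps>0$ the following holds.
\begin{enumerate}
\item The system (\ref{ham}) has a whiskered $n$-torus $\mathcal T$ with rotation
vector $\omega$, which is $O(\sqrt\eps)$-close to $\{p=0,\,x=0\}$.
\item There is a real-analytic function $\fS$ on $\T^n$, independent of
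$\rho',\sigma'$, whose critical points give distinct orbits homoclinic to
$\mathcal T$ and following $\gamma$. In particular there are at least $n+1$ such
orbits. For $k\neq0$,
\begin{equation}\label{four}
|\fS_k|\leq C\sqrt\eps\,
\exp\Big(-\rho'\frac{|k\cdot\omega|}{\sqrt\eps}-\sigma'|k|\Big).
\end{equation}
\item Along each of these orbits, $m$ angles are bounded away from zero, and
$\vartheta_j\leq e^{-(1-o(1))E_j}$ for $j=1,\ldots,n$ as $\eps\to0$.
\end{enumerate}
\end{theorem}

No lower bound can hold for every $H_1$, since $H_1$ may be independent of
$\varphi$. We prove one for almost every $H_1$, in the sense of prevalence
\cite{HSY}. For $\bk=(k,l)\in\Z^n\times\Z^d$, let
$$|\bk|_*=\sigma|k|+\sigma_x|l+B^Tk|=\log\sup_{\cD}|e^{i\bk\cdot q}|.$$
Fix non-zero weights $\varpi_\bk=\overline{\varpi_{-\bk}}$ with
$\sum|\varpi_\bk|e^{|\bk|_*}<\infty$, and put
\begin{equation}\label{rand}
W(q)=\sum_{\bk=(k,l),\ k\neq0}a_\bk\,\varpi_\bk\,e^{i\bk\cdot q},
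\qquad a_{-\bk}=\overline{a_\bk}.
\end{equation}
Subject to this symmetry, the real and imaginary parts of the $a_\bk$ are
independent and uniformly distributed on $[-1,1]$. Adding $W$ to $H_1$ does not
change $U$, $\gamma$ or $\rho$. Our main result is the following.

\begin{theorem}\label{main}
Let $H_1$ satisfy Assumption \ref{ass}, and suppose that
$|\varpi_\bk|\geq e^{-L|\bk|}$ for some $L$. For almost every $W$ there is
$\eps_0>0$ such that, for all $\eps\in(0,\eps_0)$, the torus $\mathcal T$ of the
system $H_0+\eps(H_1+W)$ has two transverse homoclinic orbits following $\gamma$,
with the following properties.
\begin{enumerate}
\item For $j=1,\ldots,n$ and a constant $C$,
$$(1-o(1))E_j\leq\log(1/\vartheta_j)\leq CE_j.$$
\item If $|\varpi_\bk|=e^{-(1+o(1))|\bk|_*}$ as $|\bk|\to\infty$, then
\begin{equation}\label{sharp}
\lim_{\eps\to0}\frac{\log(1/\vartheta_j)}{E_j(\eps)}=1,\qquad j=1,\ldots,n.
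\end{equation}
\end{enumerate}
\end{theorem}

For example, (ii) applies to $\varpi_\bk=e^{-|\bk|_*}|\bk|^{-n-d-1}$. Thus
(\ref{sharp}) is prevalent among the perturbations that are bounded and
holomorphic on $\{|p|<r_0\}\times\cD$ and have the given average $U$. Theorem \ref{main}
and Propositions \ref{lattice} and \ref{generic} have the following consequence.

\begin{corollary}\label{cor}
Let $H_1$ be arbitrary, and let $W_0(x)$ be the analogue of (\ref{rand}) formed by
the harmonics $(0,l)$, $l\neq0$. For almost every $W_0$, Theorem \ref{main} applies
to $H_1+W_0$, after a translation in $x$ and the addition of a constant. The
angles in Theorem \ref{main} satisfy
$$\prod_{j=1}^n\log(1/\vartheta_j)\asymp\eps^{-1/2}$$
for every Diophantine $\omega$. If $\tau=n-1$, then
$\log(1/\vartheta_j)\asymp\eps^{-1/(2n)}$ for all $j$. For almost every $\omega$,
$\log(1/\vartheta_j)=\eps^{-1/(2n)+o(1)}$.
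\end{corollary}

\noindent{\em Remark.} Theorem \ref{pot} below applies directly to the model of
\cite{RT}, with arm lengths $1=l_0<l_1<\ldots<l_m$. The variational equations
normal to $\gamma$ are
$l_i^2\ddot z_i=(\cos x_\gamma+l_1+\ldots+l_i)z_i$. Their coefficients are positive,
so $\gamma$ is transverse. This gives the Fourier estimate of \cite{RT} and, using
both branches of $\gamma$, the $2n+2$ homoclinic orbits, without either condition
on the exponents.

\medskip\noindent{\em Remark.} We find the exponents but not the prefactors, and we
do not decide transversality for any individual $H_1$. The exact constant in
(\ref{sharp}) is proved for the domains (\ref{tube}), which are the usual complex
strips when $B=0$. For a usual strip with $B\neq0$, apply Theorem \ref{main}(i) to
a smaller domain (\ref{tube}) inside it. This gives prevalent transversality in that
class too, with the exponents determined up to constant factors.

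\medskip
The splitting potential $\fS$ goes back to Eliasson \cite{El}, and Delshams and
Guti\'errez \cite{DG00}. We construct it by a variational Lyapunov--Schmidt
reduction, as in Berti and Bolle \cite{BB}, but in complex time. For the lower
bound we do not approximate $\fS$ by a Melnikov function. We show that each
dominant harmonic of $\fS$ can be moved, almost independently of the others, by a
suitable change of $H_1$. We then use the monotonicity of eigenvalues, as in
Wegner's estimate \cite{We}, and a Borel--Cantelli argument of the kind used by
Kaloshin and Hunt \cite{KH}. All values of $\eps$ can be included because a
degenerate {\em minimum} is a phenomenon of codimension two.

Section 2 studies $\gamma$ in complex time, and Section 3 constructs $\fS$.
Section 4 proves Theorem \ref{upper} and computes the response of $\fS$ to a change
of $H_1$. Section 5 proves Theorem \ref{main}. The version of the KAM theorem that
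we need is proved in Section 6, and the Appendix contains three auxiliary
propositions.

\newsec{Unperturbed system analysis}

Lift $x_\gamma$ to $\R^d$, so that it goes from $0$ to $2\pi\ell$, $\ell\in\Z^d$.
Let $c_0>0$ be the maximum of the sup-norm of $\dot x_\gamma$ on $\R$.

\begin{lemma}\label{strip}
One has $0<\rho<\infty$. The function $M$ is convex, $M(b)\geq c_0b$, and
$M(b)\to\sigma_x$ as $b\to\rho$.
\end{lemma}
\begin{proof}
The real orbit is bounded, so the complex flow extends it to a strip, and
$\rho>0$. By the three lines theorem for the harmonic functions
$\pm\Im x_{\gamma,j}$, the supremum of $|\Im x_\gamma|$ on the line $\Im t=b$ is a
convex function of $b$. It is also even, so it equals $M(b)$ for $b\geq0$. Hence
$M(b)\geq c_0b$ and $\rho<\infty$.

Suppose that $\lim_{b\to\rho}M(b)<\sigma_x$. Then $\dot y_\gamma=-DU(x_\gamma)$ is
bounded in $|\Im t|<\rho$. Modulo periods, $\gamma$ therefore stays in a compact
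part of the domain of $\Hs$. The flow continues it to a wider strip on which
$M<\sigma_x$, a contradiction.
\end{proof}

Fix $\lambda>0$ such that $\lambda\rho\leq\pi/2$ and $2\lambda$ is less than the
unstable exponents of $O$. Applying the complex flow near $O$, we see that $\gamma$
approaches its limits at the rate $e^{-2\lambda|t|}$ in each strip
$|\Im t|\leq b<\rho$.

Call $(t,t')$ a {\em double point} if $t\neq t'$ and
$x_\gamma(t)-x_\gamma(t')\in2\pi\Z^d$. The next lemma does not use transversality.

\begin{lemma}\label{double}
For all but countably many $b\in(0,\rho)$, there is no double point with
$\Im t=\Im t'=b$. On the real line, one of two cases occurs. Either there are only
countably many double points, or $x_\gamma(c-t)\equiv x_\gamma(t)$ for some real $c$
and there are only countably many double points with $t,t'>c/2$.
\end{lemma}
\begin{proof}
The condition $x_\gamma(t)-x_\gamma(t')\in2\pi\Z^d$ defines an analytic set with
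countably many components, each a point or a curve. On a curve neither $t$ nor $t'$
is constant, and $\dot x_\gamma(t)\,dt=\dot x_\gamma(t')\,dt'$. The energy identity
$K^{-1}\dot x_\gamma\cdot\dot x_\gamma=-2U(x_\gamma)\not\equiv0$ gives $dt^2=dt'^2$,
so $t'=c\pm t$.

The case $t'=t+c$ with real $c\neq0$ is impossible, since $\dot x_\gamma$ is not
periodic. If $t'=c-t$ and $\Im t=\Im t'=b$, then $b=\frac12\Im c$. This proves the
first claim. For the same reason of non-periodicity, at most one real $c$ occurs
with $t'=c-t$. For this $c$, the difference $x_\gamma(c-t)-x_\gamma(t)$ is constant
and vanishes at $t=c/2$.
\end{proof}

The following lemma is the reason why $\rho$ is the right width. It provides
functions whose Melnikov integrals are almost as large as analyticity allows.

\begin{lemma}\label{peak}
Let $\eta>0$. There exist $\rho'<\rho$, arbitrarily close to $\rho$, and
trigonometric polynomials $\chi,\chi_1$ on $\T^d$ with $\chi(0)=0$, which have the
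following property. Given $\rho_1\in(\rho',\rho)$ and $C_0>0$, there are $C,c>0$
such that for all $\nu\geq0$ and $l_*\in\R^d$ one can find
$g(x)={\rm const}\cdot e^{il\cdot x}$, with $l\in l_*+\Z^d$, satisfying
\begin{equation}\label{gb}
|l|\leq\frac{\nu}{c_0}+C,\qquad \sup_{|\Im t|\leq\rho'}|g(x_\gamma(t))|\leq C,
\qquad\sup_{|\Im x|\leq\sigma_x}|g(x)|\leq Ce^{\eta\rho'\nu},
\end{equation}
and
\begin{equation}\label{gl}
\Big|\int_\R(\chi^3\chi_1g)(x_\gamma(t))\,e^{v(t)+i\nu t}\,dt\Big|
\geq c\,(1+\nu)^{-1/2}e^{-\rho'\nu}
\end{equation}
for every $v$ holomorphic in $|\Im t|<\rho_1$ with $|v|\leq\min(C_0,c(1+\nu))$.
\end{lemma}
\begin{proof}
Let $f$ be a non-constant component of $\pm x_\gamma$. Away from the zeros of
$f''$, the set $\{\Im f'=0\}$ is a smooth curve. Its points with $\Im f''=0$ are the
critical points of the function $\Im t$ on it. By Sard's theorem, for almost every
$b$ all critical points of $\Im f$ on the line $\Im t=b$ are non-degenerate. Using
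Lemmas \ref{strip} and \ref{double}, choose $\rho'$ with this property for every
such $f$, with no double points on $\Im t=\rho'$, and with
$\sigma_x-M(\rho')\leq\eta c_0\rho'$.

Choose a signed coordinate vector $\mathbf e$ such that, for
$f=\mathbf e\cdot x_\gamma$, the maximum of $\Im f$ on the line $\Im t=\rho'$ is
$M(\rho')$. Since $\Im f\to0$ at infinity, there are finitely many maximum points.
Let $t_*$ be one of them. Then $f'(t_*)$ is real. By convexity,
$\Im f(t_*-i\delta)\leq(1-\delta/\rho')M(\rho')$ for small $\delta>0$, and so
$f'(t_*)\geq M(\rho')/\rho'\geq c_0$.

Put $\chi=e^{i\mathbf e\cdot x}-1$, which does not vanish at $x_\gamma(t_*)$. As
there are no double points on the line, we can choose $\chi_1$ which is non-zero at
$x_\gamma(t_*)$ and vanishes at the images of the other maximum points.

Suppose first that $\nu\geq\nu_0$, with $\nu_0$ large. Put $\nu_*=\nu/f'(t_*)$, and
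take $l=-\nu_*\mathbf e+l_0\in l_*+\Z^d$ with $l_0\in[-\frac12,\frac12]^d$. Then
$g=e^{-\nu_*M(\rho')}e^{il\cdot x}$ satisfies (\ref{gb}). Move the contour in
(\ref{gl}) to $\Im t=\rho'$. The modulus of the integral becomes
$$e^{-\rho'\nu}\Big|\int\mathcal A(t)\,e^{\nu_*\Psi(t)}dt\Big|,\qquad
\Psi(t)=-i\big[f(t)-f(t_*)-f'(t_*)(t-t_*)\big],$$
where $\mathcal A=(\chi^3\chi_1)(x_\gamma)\,e^{il_0\cdot x_\gamma+v}$. On this line
$\Re\Psi=\Im f-M(\rho')\leq0$, with non-degenerate maxima, and $\Psi'(t_*)=0$. The
amplitude $\mathcal A$ and its derivative are uniformly bounded and decay
exponentially. Moreover $|\mathcal A(t_*)|$ is bounded below, and $\mathcal A$
vanishes at the other maxima. Laplace's method gives
$$\int\mathcal A\,e^{\nu_*\Psi}dt=
\mathcal A(t_*)\Big(\frac{2\pi}{i\nu_*f''(t_*)}\Big)^{1/2}+O(\nu_*^{-1}).$$
This proves (\ref{gl}) if $\nu_0$ is large enough.

Now let $\nu\leq\nu_0$, and take $l_0\in(l_*+\Z^d)\cap[-\frac12,\frac12]^d$. Push
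forward to $\T^d$, by $x_\gamma$, the finite measure
$(\chi^3\chi_1)(x_\gamma)\,e^{il_0\cdot x_\gamma+i\nu t}dt$ on $\R$. The image is not
zero. In the first case of Lemma \ref{double}, this is because $x_\gamma$ is
injective off a countable set. In the second case the same argument applies on
$t>c/2$, with $e^{i\nu t}$ replaced by $e^{i\nu t}+e^{i\nu(c-t)}\not\equiv0$.

Hence the image has a non-zero Fourier coefficient. By compactness in $(\nu,l_0)$,
we can choose $l\in l_0+\Z^d$ in a fixed bounded set so that the integral in
(\ref{gl}), with $g=e^{il\cdot x}$ and $v=0$, is bounded away from zero. This
persists for $|v|\leq c(1+\nu_0)$ if $c$ is small.
\end{proof}

Let $C^j_\lambda$ be the space of $C^j$ functions on $\R$ whose derivatives up to
order $j$ are $O(e^{-\lambda|t|})$, with the weighted sup-norm. Let $\mathbb J$ be
the symplectic matrix in the variables $(y,x)$.

\begin{lemma}\label{lin}
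Let $|\Re s|\leq1$ and $|\Im s|\leq\rho'<\rho$, and evaluate $\gamma$ at $s+t$. The
operator
$$(v,\mm_0)\mapsto\Big(\dot v-\mathbb JD^2\Hs(\gamma)v-\mm_0(\dot x_\gamma,0),\
\int_\R\dot x_\gamma\cdot v_x\,dt\Big)$$
is an isomorphism $C^1_\lambda\times\C\to C^0_\lambda\times\C$. Its inverse is
bounded uniformly in $s$.
\end{lemma}
\begin{proof}
We use Palmer's lemma \cite{Pa}. If $\mathcal A(t)$ tends to the same hyperbolic
matrix at both ends, then $d/dt-\mathcal A$ is Fredholm of index zero, and its range
is the annihilator of the bounded solutions of the adjoint equation. The weight
does not affect this, because $\lambda$ is less than the exponents.

A solution of the variational equation is holomorphic in the strip, and is bounded
on one horizontal line if and only if it is bounded on all of them. So the kernel
is spanned by $\dot\gamma$. Since the system is Hamiltonian, the range is the
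annihilator of $D\Hs(\gamma)$. The pairing of $(\dot x_\gamma,0)$ with
$D\Hs(\gamma)$, and the value of the second component at $v=\dot\gamma$, both equal
$\int\dot x_\gamma\cdot\dot x_\gamma\,dt$. By Cauchy's theorem this integral is
independent of $s$, and it is positive. Uniformity follows by compactness.
\end{proof}

\newsec{Structural stability and the splitting potential}

In this section $z=(p,q)$ with $p=(I,y)$, $q=(\phi,x)$, and
\begin{equation}\label{nf}
H=\Omega\cdot I+\tfrac12AI\cdot I+\Hs(y,x)+F(z).
\end{equation}
The phase space is the quotient by the translations $\phi\to\phi+2\pi k$ and
$(\phi,x)\to(\phi-2\pi Bl,x+2\pi l)$, $k\in\Z^n$, $l\in\Z^d$. The vector
$\Omega\in\R^n$ satisfies (\ref{dio}), and we write
$D_\Omega=\Omega\cdot\partial_\theta$. All constants depend on $\Omega$ only through
$c_\omega$ and $\tau$. In particular, they are independent of $|\Omega|$.

Fix $\rho'<\rho$, $\sigma'>0$ and a small $r>0$. Let $F$ be a bounded holomorphic
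function, possibly not real, on the $r$-neighbourhood of the complex cylinder
$$\{I=0,\ |\Im\phi|\leq\sigma',\ (y,x)=\gamma(t),\ |\Im t|\leq\rho'\}.$$
Let $\mu$ be its sup-norm. The following form of Graff's theorem \cite{Gr} is proved
in Section 6.

\begin{theorem}\label{kam}
If $\mu$ is small enough, there is an isotropic embedding
$w(\theta)=(0,0,\theta,0)+\tilde w(\theta)$ such that the curves
$w(\theta+\Omega t)$ are orbits of $H$. The function $\tilde w$ is periodic, and is
$O(\mu)$ for $|\Im\theta|<\sigma'+r/2$. It is holomorphic in $(\theta,F)$ and real
for real data. Up to a shift of $\theta$, it is the only invariant embedding with
frequency $\Omega$ and with $|\tilde w|<c$ on this strip.
\end{theorem}

The lifts of this torus at the two ends of $\gamma$ are $w_-=w$ and
$$w_+(\theta)=w(\theta+2\pi B\ell)+(0,0,-2\pi B\ell,2\pi\ell).$$
Their periodic parts are $\tilde w_-=\tilde w$ and
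$\tilde w_+=\tilde w(\cdot+2\pi B\ell)$. On both lifts $H$ has the same constant
value $e$.

Put $\kappa_+(t)=(1+e^{-\lambda t})^{-1}$, $\kappa_-=1-\kappa_+$ and
$\psi=\kappa_+'$. Take parameters $s,\theta$ with $|\Re s|<1$,
$|\Im s|\leq\rho'$, $|\Im\theta|\leq\sigma'$. Evaluating $\gamma,\kappa_\pm,\psi$ at
$s+t$, we look for a curve $z(t)$, $t\in\R$, and multipliers $\mm\in\C^n$,
$\mm_0\in\C$, such that
\begin{gather}
\dot q=\partial_pH,\qquad
\dot p=-\partial_qH+(\mm\,\psi,\ \mm_0\,\dot x_\gamma),\label{forced}\\
\int_\R\psi\,(\phi-\theta-\Omega t)\,dt=0,\qquad
\int_\R\dot x_\gamma\cdot(x-x_\gamma)\,dt=0.\label{gauge}
\end{gather}
The curve is to have the form
\begin{equation}\label{ans}
z(t)=(0,y_\gamma,\theta+\Omega t,x_\gamma)+\sum_\pm\kappa_\pm\,
\big[(0,0,c_\pm,0)+\tilde w_\pm(\theta+c_\pm+\Omega t)\big]+u(t),
\end{equation}
with $c_\pm\in\C^n$ and $u\in C^1_\lambda$. Such a curve is asymptotic to
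$w_\pm(\theta+c_\pm+\Omega t)$ as $t\to\pm\infty$.

\begin{theorem}\label{pot}
If $\mu$ is small enough, there are functions $Z(s,\theta)$ and $\fS(\alpha)$,
holomorphic in their arguments and in $F$, and real for real data, with the
following properties.
\begin{enumerate}
\item For $|\Im s|\leq\rho'$ and $|\Im\theta|\leq\sigma'$,
$$Z(s,\theta)=(0,y_\gamma(s),\theta,x_\gamma(s))+O(\mu).$$
For $\pm\Re s\geq0$ one has $Z=w_\pm(\theta+c_\pm)+O(e^{-\lambda|s|})$ with
$c_\pm=O(\mu)$. The curve $z(t)=Z(s+t,\theta+\Omega t)$ solves
(\ref{forced})--(\ref{ans}).
\item $\fS$ is a function on $\T^n$ with zero mean, and
$|\fS_k|\leq C\mu\,e^{-\rho'|k\cdot\Omega|-\sigma'|k|}$.
\item For real $F$, distinct critical points $\alpha$ of $\fS$ give distinct
homoclinic orbits $Z(t,\alpha+\Omega t)$.
\item At $Z(0,\alpha)$, the $m$ largest angles between the whiskers are bounded
below. The angle $\vartheta_j$ and the $j$th largest singular value of
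$D^2\fS(\alpha)$ agree up to a factor $C(1+|\Omega|)^2$.
\end{enumerate}
\end{theorem}
\begin{proof}
{\em Existence.} Let $X$ be the vector field of $H-\Omega\cdot I$. Both $X$ and $DX$
are bounded independently of $\Omega$, and
$D_\Omega\tilde w_\pm=X(w_\pm)=O(\mu)$. For $\pm t\geq0$ write
$z=w_\pm(\theta+c_\pm+\Omega t)+\zeta$. Then $\zeta$ and $\dot\zeta$ are
$O(e^{-\lambda|t|})$, uniformly in $\Omega$. The residual of (\ref{forced}) is
$\dot\zeta-X(w_\pm+\zeta)+X(w_\pm)$ minus the forcing term.

So the residuals of (\ref{forced}) and (\ref{gauge}) define a map with values in
$C^0_\lambda\times\C^{n+1}$. It is holomorphic in $(s,\theta)$, in $F$, and in the
unknowns $(u,c_\pm,\mm,\mm_0)$. It is bounded on a fixed ball in the last two
groups of variables, and vanishes when $F$ and the unknowns vanish.

At that point its derivative in the unknowns is independent of $\Omega$ and
$\theta$. It consists of the operator of Lemma \ref{lin} and the three expressions
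$$\dot u_I-\mm\psi,\qquad \dot u_\phi+\psi\,(c_+-c_-)-Au_I,\qquad
\int\psi u_\phi\,dt+\tfrac12(c_++c_-).$$
Since $\int\psi\,dt=1$, these determine in turn $(\mm,u_I)$, then $(c_+-c_-,u_\phi)$,
then $c_++c_-$. Hence the derivative has a uniformly bounded inverse. The implicit
function theorem gives a solution $z(t;s,\theta)$, with all unknowns $O(\mu)$, which
is unique in a fixed ball.

By uniqueness, $z(t+c;s,\theta)=z(t;s+c,\theta+\Omega c)$ for small real $c$, with
the same multipliers. Therefore $Z(s+t,\theta+\Omega t)=z(t;s,\theta)$ defines $Z$ on
the whole strip, and (i) follows. Also $(\partial_s+D_\Omega)\mm=0$. Thus the $k$th
Fourier coefficient of $\mm$ in $\theta$ is $\mm_ke^{-ik\cdot\Omega s}$, where
\begin{equation}\label{mk}
|\mm_k|\leq C\mu\,e^{-\rho'|k\cdot\Omega|-\sigma'|k|}.
\end{equation}

{\em The potential.} Put $s=0$ and $\theta=\alpha$. The forms $w_\pm^*(p\,dq)$ are
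closed and have the same periods. Let $\mathcal B_\pm$ be their primitives. Up to a
constant, define
\begin{equation}\label{act}
\fS(\alpha)=\lim_{T\to\infty}\Big[\int_{-T}^T(p\cdot\dot q-H+e)\,dt
-\mathcal B_+(\alpha+c_++\Omega T)+\mathcal B_-(\alpha+c_--\Omega T)\Big].
\end{equation}
The limit converges exponentially fast, and is periodic in $\alpha$.

Let $\alpha$ vary, and let $H$ vary by a function $\delta H$ that vanishes on the
torus together with its differential. By Theorem \ref{kam}, the torus and $e$ do not
change. Integrate by parts in (\ref{act}). The boundary terms $p\,\delta q$ cancel
the variations of $\mathcal B_\pm$ in the limit. Differentiating (\ref{gauge}) gives
$\int\psi\,\delta\phi\,dt=\delta\alpha$ and
$\int\dot x_\gamma\cdot\delta x\,dt=0$. With (\ref{forced}) we obtain, up to a term
independent of $\alpha$,
\begin{equation}\label{var}
\delta\fS=-\,\mm\cdot\delta\alpha-\int_\R\delta H(z(t))\,dt.
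\end{equation}
In particular $D\fS=-\mm$, and (\ref{mk}) gives (ii).

The energy is the same at both ends of $z$, so
$$\mm\cdot\int\psi\,\dot\phi\,dt+\mm_0\int\dot x_\gamma\cdot\dot x\,dt=0.$$
The last integral is bounded below. Hence $\mm_0=\mathsf c\cdot\mm$ with
$|\mathsf c|\leq C(1+|\Omega|)$. At a critical point of $\fS$ both multipliers
vanish, and $z$ is a homoclinic orbit.

If two such orbits differ by a time shift, the shift is small, because both are
close to $\gamma$. The second integral in (\ref{gauge}) is strictly monotone under
small shifts, so the shift is zero. The first integral then determines $\alpha$.
This proves (iii).

{\em The angles.} Let $z$ be such an orbit, and $\cL=d/dt-DX(z(t))$. It acts from
the space $\mathcal X$ of curves
$$\zeta=u+\sum_\pm\kappa_\pm\,Dw_\pm(\alpha+c_\pm+\Omega t)\,\xi_\pm,
\qquad\|\zeta\|=\|u\|_{C^1_\lambda}+|\xi_+|+|\xi_-|,$$
to $C^0_\lambda$. Let
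$\mathsf g\zeta=(\int\psi\zeta_\phi\,dt,\int\dot x_\gamma\cdot\zeta_x\,dt)$, and let
$\mathsf f(\mm,\mm_0)$ be the forcing term in (\ref{forced}). By the first part of
the proof, the operator
\begin{equation}\label{bord}
(\zeta,\mm,\mm_0)\mapsto(\cL\zeta-\mathsf f(\mm,\mm_0),\ \mathsf g\zeta)
\end{equation}
has a uniformly bounded inverse. Denote the preimage of $(0,g)$ by
$(\zeta_g,\cM g)$. Here $\cM$ is a square matrix of order $n+1$, and $\cM=O(\mu)$.

Differentiation of $z$ in $\alpha$ gives
$\cM(\xi,0)=-(D^2\fS\,\xi,\ \mathsf c\cdot D^2\fS\,\xi)$. Also
$\cM\,\mathsf g\dot z=0$, where $|\mathsf g\dot z|\leq C(1+|\Omega|)$ and the last
component of $\mathsf g\dot z$ is bounded below. So $\cM$ has a zero singular value,
and its other singular values agree with those of $D^2\fS$ up to a factor
$C(1+|\Omega|)^2$.

Let $\cL_\pm$ be the restrictions of $\cL$ to the half-lines $\pm t\geq0$. For
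$F=0$ they are onto, their kernels have dimension $n+d$, and evaluation at $t=0$ is
injective on the kernels. For small $\mu$ these properties persist, with uniform
bounds. By the implicit function theorem on each half-line, the values at $t=0$ of
the kernel elements form the tangent planes $V_\pm$ of the two whiskers. The number
of angles with sine at most $\delta$ is the largest dimension of a subspace of
$V_-$ on which ${\rm dist}(\zeta,V_+)\leq\delta|\zeta|$. Let $\delta$ be small.

Suppose that $|\cM g|\leq\delta|g|$ on a $j$-dimensional subspace. Using bounded
right inverses of $\cL_\pm$, we find $\zeta^\pm\in\ker\cL_\pm$, linear in $g$, with
$\zeta^\pm=\zeta_g+O(\delta|g|)$ on the half-lines. Then
$$|\zeta^+(0)-\zeta^-(0)|\leq C\delta|g|,\qquad
|g|\leq C\|\zeta_g\|\leq C|\zeta^-(0)|+C\delta|g|.$$
So at least $j$ angles are $O(\delta)$.

Conversely, suppose that ${\rm dist}(\zeta^-(0),V_+)\leq\delta|\zeta^-(0)|$ on a
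$j$-dimensional subspace of $V_-$. Let $\zeta^+(0)$ be the projection of
$\zeta^-(0)$ to $V_+$. Join the two solutions by a cut-off on $0\leq t\leq1$. This
gives $\zeta\in\mathcal X$ with $\zeta(0)=\zeta^-(0)$ and
$\|\cL\zeta\|\leq C\delta|\zeta(0)|$. For $g=\mathsf g\zeta$, the invertibility of
(\ref{bord}) yields
$$\|\zeta-\zeta_g\|+|\cM g|\leq C\delta|\zeta(0)|.$$
Hence $|g|\geq c|\zeta(0)|$, and $\cM$ has at least $j$ singular values that are
$O(\delta)$. In particular $j\leq n+1$. This proves (iv).
\end{proof}

By the uniqueness statements, neither the torus nor $\fS$ depends on the choice of
$\rho',\sigma',r$, once $\mu$ is small enough.

\newsec{Upper bounds and the response of the potential}

We apply Section 3 to $H_0+h^2P$, where $h>0$ is small and $P$ is a variable
perturbation. Let $U_P$ be the $\varphi$-average of $P(0,q)$. Let $\cD_\beta$ be the
domain (\ref{tube}) with both widths multiplied by $1-\beta$, and let
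$\|\cdot\|_\beta$ be the sup-norm on $\{|p|<r_0\}\times\cD_\beta$.

Given $\rho'<\rho$ and $\sigma'<\sigma$, choose $\rho'',\sigma''$ and $\beta>0$ with
$$\rho'<\rho''<\rho,\qquad M(\rho'')<(1-3\beta)\sigma_x,\qquad
\sigma'<\sigma''<(1-3\beta)\sigma.$$
Put $\Omega=\omega/h$, and
$$N'(k)=\rho'|k\cdot\Omega|+\sigma'|k|,\qquad\|f\|'=\sum_{k\neq0}|f_k|\,e^{N'(k)}.$$
Let $E'_j$ be the successive minima of $N'$. They are attained at linearly
independent integer vectors $k_j$, and we choose the signs so that
$k_j\cdot\omega>0$. By Proposition \ref{lattice}, $E_1'\geq ch^{-1/(1+\tau)}$.
Therefore every power of $h$ is $e^{o(E'_1)}$.

\subsubsection*{Proof of Theorem \ref{upper}}

Scale $p\to hp$, divide the Hamiltonian by $h^2$, and pass to the variables
$(I,y,\phi,x)$. Up to a constant, we obtain
\begin{equation}\label{scaled}
\Omega\cdot I+\tfrac12AI\cdot I+\tfrac12Ky\cdot y+P(0,q)+O(h).
\end{equation}
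By (\ref{dio}), the equation $\omega\cdot\partial_\phi Y=U_P(x)-P(0,q)$ has a
zero-mean solution, bounded after an arbitrarily small loss of analyticity. The
shift $p\to p+hDY(q)$ brings (\ref{scaled}) to the form (\ref{nf}), with
$$F=U_P-U+O(h).$$
This $F$ depends holomorphically on $P$.

Apply Theorem \ref{pot} with the widths $\rho'',\sigma''$, and fix a large constant
$R$. For small $h$ we get a map $P\mapsto\fS[P]$. It is holomorphic and bounded in
the norm $\|\cdot\|'$ on the complex set $\|P\|_{3\beta}<2R$,
$\|U_P-U\|_{3\beta}<c$. Let
$$\mathcal P_h=\{P\mbox{ real}:\ \|P\|_0\leq R,\ \|U_P-U\|_0\leq Rh\}.$$
Theorem \ref{pot}(ii) and Cauchy's inequalities give, for $P\in\mathcal P_h$,
\begin{equation}\label{der}
\|\fS[P]\|'\leq Ch,\qquad\|D\fS[P]G\|'\leq C\|G\|_{3\beta},\qquad
\|D^2\fS[P](G,\tilde G)\|'\leq C\|G\|_{3\beta}\|\tilde G\|_{3\beta}.
\end{equation}

If a unit vector $\xi$ is orthogonal to $k_1,\ldots,k_{j-1}$, only harmonics with
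$N'(k)\geq E_j'$ contribute to the Hessian of $\fS$ applied to $\xi$. So this vector
has norm at most $C(E_j')^2e^{-E_j'}$. By the min-max principle and Theorem
\ref{pot}(iv), at every critical point of $\fS[P]$,
\begin{equation}\label{up}
\vartheta_j\leq h^{-C}e^{-E_j'}.
\end{equation}
Now take $h=\sqrt\eps$ and $P=H_1$. A function on $\T^n$ has at least $n+1$ critical
points, and $E'_j\geq\min(\rho'/\rho,\sigma'/\sigma)E_j$. Since $\rho'<\rho$ and
$\sigma'<\sigma$ are arbitrary, Theorem \ref{upper} follows.\hfill$\Box$

\subsubsection*{Moving one harmonic}

The shift $p\to p+hDY(q)$ changes $p\,dq$ by an exact form. It preserves
(\ref{forced}) and (\ref{gauge}). Hence (\ref{act}) and (\ref{var}) can be computed
before the shift, where a variation $G(q)$ of $P$ is also the variation of the
Hamiltonian. If $G$ and $DG$ vanish on the torus, then, up to a constant,
\begin{equation}\label{mel}
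(D\fS[P]G)(\alpha)=-\int_\R G(Z(t,\alpha+\Omega t))\,dt.
\end{equation}

\begin{lemma}\label{resp}
Let $0<\eta<1$. One can choose $\rho'>(1-\eta)\rho$, $\sigma'>(1-\eta)\sigma$ and
$C$ so that the following holds for small $h$. For every $P\in\mathcal P_h$ and
$k\in\{k_1,\ldots,k_n\}$, there is a trigonometric polynomial
$$G=\sum_{|\bk|_*\leq CN'(k)}G_\bk\,e^{i\bk\cdot q},\qquad
|G_\bk|\leq e^{4\eta N'(k)-|\bk|_*},$$
with zero $\varphi$-average, such that
$$\big\|D\fS[P]G-e^{-N'(k)}e^{ik\cdot\alpha}\big\|'\leq Ch^{1/2}.$$
\end{lemma}
\begin{proof}
Take $\rho',\chi,\chi_1$ from Lemma \ref{peak}, and $\sigma'$ with
$\sigma-\sigma'\leq\eta\sigma'$. Fix $\rho_1\in(\rho',\rho'')$ and
$\sigma_1\in(\sigma',\sigma'')$. Put $\nu=k\cdot\Omega$. By Proposition
\ref{lattice}, $h\nu\leq C$ and $h|k|\to0$.

{\em Step 1: a function vanishing on the torus.} Apply Theorem \ref{kam} with a
width close to $\sigma$. It shows that the torus projects to a graph $x=X(\phi)$,
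with $X=O(h)$ for $|\Im\phi|<(1-\beta/2)\sigma$. Let
$$\Theta(x)=e^{-x\cdot x}\prod_j\frac{\sin(x_j/2)}{x_j/2},\qquad
\tilde\chi(\phi,x)=\chi(x)-\sum_{l\in\Z^d}\Theta(x+2\pi l)\,f(\phi-2\pi Bl).$$
For any periodic $f$, the function $\tilde\chi$ is periodic in $(\varphi,x)$. We have
$\Theta(0)=1$ and $\Theta(2\pi l)=0$ for $l\neq0$. So the condition
$\tilde\chi(\phi,X(\phi))=0$ has the form $({\rm id}+O(h))f=\chi\circ X=O(h)$, in the
space of bounded periodic holomorphic functions on the strip. Its solution is
$O(h)$. Thus $\tilde\chi$ vanishes on the torus, and $\tilde\chi-\chi$ and
$\partial_\phi\tilde\chi$ are $O(h)$ on $\cD_\beta$.

{\em Step 2: the curves $Z$.} Write the $q$-component of $Z$ as
$(\theta,x_\gamma(s))+u(s,\theta)$, so that $u=O(h)$. The first equation in
(\ref{forced}) gives $(\partial_s+D_\Omega)u=O(h)$. By Cauchy's inequality in $s$,
$\omega\cdot\partial_\theta u=O(h^2)$ on a smaller domain. Let $\bar u$ be the
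$\theta$-average of $u$. By (\ref{dio}),
\begin{equation}\label{ubar}
u(s,\theta)=\bar u(s)+O(h^2),\qquad\bar u=O(h),\qquad
\mbox{for }|\Im s|\leq\rho_1,\ |\Im\theta|\leq\sigma_1.
\end{equation}

{\em Step 3: the test function.} Let $g={\rm const}\cdot e^{il\cdot x}$ be given by
Lemma \ref{peak} with $l_*=B^Tk$, and put $v=i(k,l)\cdot\bar u$. By (\ref{gb}),
$$|v|\leq C_1h(|k|+|l|)\leq C_1h\nu/c_0+o(1),$$
where $C_1$ comes from (\ref{ubar}). Since $h\nu$ is bounded, we can fix $C_0$ in
advance so that $|v|\leq\min(C_0,c(1+\nu))$ for small $h$. Hence (\ref{gl}) applies
to $v$.

The function $\mathcal E=e^{-\sigma'|k|}e^{ik\cdot\phi}g(x)$ is a multiple of a
single harmonic $e^{i\bk_0\cdot q}$, with $|\bk_0|_*\leq CN'(k)$. On $\cD$ it is
bounded by $Ce^{\eta N'(k)}$. Choose a non-zero component $k^{(j)}$ of $k$, and set
$$G^0=\frac1{ik^{(j)}}\,\partial_{\phi_j}\big(\tilde\chi^3\chi_1\mathcal E\big)
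=\tilde\chi^2\,(\chi+O(h))\,\chi_1\,\mathcal E.$$
This function has zero average, and (\ref{mel}) applies to it.

By Theorem \ref{pot}(i), $\tilde\chi(Z)=O(e^{-\lambda|s|})$. Also
$\tilde\chi(Z)=\chi(x_\gamma(s))+O(h)$. Since $|k|+|l|\leq C/h$, (\ref{ubar}) gives
$$G^0(Z(s,\theta))=e^{-\sigma'|k|}e^{ik\cdot\theta}g(x_\gamma(s))
\Big[(\chi^3\chi_1)(x_\gamma(s))\,e^{v(s)}+O(he^{-\lambda|s|})\Big]$$
for $|\Im s|\leq\rho'$ and $|\Im\theta|\leq\sigma_1$.

Insert this into (\ref{mel}). By (\ref{gl}), the first term contributes
$\mathfrak a\,e^{-N'(k)}e^{ik\cdot\alpha}$, with
$|\mathfrak a|\geq c(1+\nu)^{-1/2}\geq ch^{1/2}$. To estimate the contribution of the
remainder to the harmonic $k'$, expand the remainder in $\theta$, and move the
contour to $\Im t=\pm\rho'$ according to the sign of $k'\cdot\Omega$. By (\ref{gb}),
this contribution is at most
$$Ch\,e^{-\sigma'|k|-\sigma_1|k'-k|-\rho'|k'\cdot\Omega|}
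\leq Ch\,e^{-N'(k')}\,e^{-(\sigma_1-\sigma')|k'-k|}.$$
Summing over $k'$, we get
$$\big\|D\fS[P](G^0/\mathfrak a)-e^{-N'(k)}e^{ik\cdot\alpha}\big\|'\leq Ch^{1/2}.$$

{\em Step 4: truncation.} The Fourier coefficients of $\tilde\chi^3\chi_1$ are at
most $Ce^{-(1-\beta)|\bk|_*}$. In the definition of $G^0/\mathfrak a$, replace this
factor by its partial sum over $|\bk|_*\leq2\eta N'(k)/\beta$, and call the result
$G$. The discarded tail and its $\phi$-derivative are $O(e^{-2\eta N'(k)})$ on
$\cD_{3\beta}$. Therefore
$$\|G-G^0/\mathfrak a\|_{3\beta}\leq Ch^{-1/2}e^{-\eta N'(k)}\leq h,$$
and by (\ref{der}) the last estimate of Step 3 holds for $G$ as well. The function
$G$ is still a $\phi_j$-derivative, so it has zero average. Finally,
$$|G_\bk|\,e^{|\bk|_*}\leq Ch^{-1/2}N'(k)\,e^{3\eta N'(k)}\leq e^{4\eta N'(k)}.$$
\end{proof}

\newsec{Proof of Theorem \ref{main}}

Let $h$ run through the numbers $1,\frac12,\frac13,\ldots$ Every small $\eps$ can be
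written as $\eps=\varkappa h^2$ with $\varkappa\in[1-2h,1]$. The system is then
$H_0+h^2P$ with
$$P=\varkappa(H_1+W).$$
For a suitable $R$, this $P$ belongs to $\mathcal P_h$, even if the real parameters
in $W$ range over $[-2,2]$. By the uniqueness in Theorem \ref{kam}, the torus
constructed for $(h,P)$ is the torus $\mathcal T$ of Theorem \ref{upper}.

We shall prove the theorem for the orbit given by a global minimum of $\fS=\fS[P]$.
The same argument applied to $-\fS$ gives the second orbit.

Fix $\eta$, and take $\rho',\sigma'$ from Lemma \ref{resp}. For small $h$, the
coefficients in that lemma satisfy
\begin{equation}\label{cost}
|G_\bk/\varpi_\bk|\leq e^{\eta_0N'(k)}.
\end{equation}
Here $\eta_0>0$ is a constant, and under the hypothesis of (ii) we can take
$\eta_0=5\eta$. Put $\eta_1=48(n+1)\eta_0$.

Call $J\in\{1,\ldots,n\}$ a {\em gap index} if $J=n$ or
$E'_{J+1}\geq(1+\eta_1)E'_J$. For a gap index $J$, set
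$$\Lambda=e^{\eta_0E_J'},\qquad\delta=\Lambda^{-24(n+1)}=e^{-\eta_1E'_J/2}.$$

Let $\mathbf v_1,\ldots,\mathbf v_n$ be the basis dual to $k_1,\ldots,k_n$. Write
$\alpha=\sum\xi_i\mathbf v_i$ and $\partial_i=\partial/\partial\xi_i$. For a real
function $f$ on $\T^n$, define the normalized gradient and Hessian
$$\Phi[f]=\big(e^{E_i'}\partial_if\big)_{i\leq J},\qquad
\sH[f]=\big(e^{(E_i'+E_l')/2}\partial_i\partial_lf\big)_{i,l\leq J}.$$
We write $\Phi,\sH$ for $\Phi[\fS],\sH[\fS]$, and $\lmin$ for the least eigenvalue.

By Proposition \ref{lattice}, $\partial_i$ multiplies the $k$th harmonic by a factor
of modulus at most $n!\,N'(k)/E'_i$, and annihilates it if $N'(k)<E_i'$. This gives
three estimates when $\|f\|'\leq1$.
\begin{itemize}
\item[(a)] $\Phi[f]$ and $\sH[f]$ are bounded by a constant. Indeed, for $i\leq l$
the entry of $\sH[f]$ is at most $C(E_l'/E_i')\,e^{-(E_l'-E_i')/2}\leq C$, and the
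bound for $\Phi[f]$ is similar.
\item[(b)] Their first and second derivatives in $\xi$ are at most $C(E_J')^4$.
\item[(c)] The harmonics outside the span of $k_1,\ldots,k_J$ contribute at most
$C(E'_J)^2e^{-\eta_1E'_J}\leq\delta$ to $\Phi[f]$ and $\sH[f]$. The other harmonics
do not depend on $\xi_{J+1},\ldots,\xi_n$.
\end{itemize}

\begin{lemma}\label{prob}
For small $h$, any fixed $\varkappa$ and $\xi^0$, and any $\delta'>0$,
$$\mathbb P\big\{|\Phi(\xi^0)|\leq\delta',\ |\lmin\sH(\xi^0)|\leq\delta'\big\}
\leq C(\Lambda^4\delta')^{J+1}.$$
\end{lemma}
\begin{proof}
Fix all the $a_\bk$ except those with $|\bk|_*\leq CE_J'$, where $C$ is the constant
of Lemma \ref{resp}. There remain $\mathsf n\leq C(E_J')^{n+d}=o(\Lambda)$ real
parameters $a\in[-1,1]^{\mathsf n}$. Cut this cube into equal cubes of side
$r\in[\frac12\Lambda^{-2},\Lambda^{-2}]$. It suffices to bound the relative measure
of the event in each small cube $\mathcal Q$.

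Consider the functions
$$f_0=-\sum_{i\leq J}e^{-E_i'}\cos(\xi_i-\xi_i^0),\qquad
f_i=e^{-E_i'}\sin(\xi_i-\xi^0_i),\quad1\leq i\leq J.$$
At $\xi^0$ we have $\Phi[f_0]=0$ and $\sH[f_0]={\rm id}$. For $i\geq1$, $\Phi[f_i]$
is the $i$th coordinate vector and $\sH[f_i]=0$.

Apply Lemma \ref{resp} at the centre of $\mathcal Q$, and take real parts of
suitable multiples of the resulting polynomials. By (\ref{cost}), we get vectors
$\mathbf a_0,\ldots,\mathbf a_J\in\R^{\mathsf n}$ with
$|\mathbf a_i|_\infty\leq C\Lambda$ such that
$$\|\partial_{\mathbf a_i}\fS-f_i\|'=o(1).$$
By the bound on $D^2\fS$ in (\ref{der}), this remains true on the concentric cube of
side $5r$, because the additional error is $O(r\Lambda)=o(1)$.

Let $\mathcal Q^*$ be the concentric cube of side $r(1+2/\mathsf n)$, so that
$|\mathcal Q^*|\leq e^2|\mathcal Q|$. For $c\in[-\Lambda^{-4},\Lambda^{-4}]^{J+1}$,
the vector $\mathbf a(c)=\sum c_i\mathbf a_i$ has sup-norm at most $r/\mathsf n$. Fix
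$a\in\mathcal Q^*$, and evaluate $(\lmin\sH(\xi^0),\Phi(\xi^0))$ at
$a+\mathbf a(c)$. By (a), and since $\lmin$ is $1$-Lipschitz, this map of $c$ is the
identity plus a map with Lipschitz constant $o(1)$. So the set of $c$ for which the
event occurs has measure at most $(C\delta')^{J+1}$.

Let $\mathcal Z\subset\mathcal Q$ be the event. For each $c$, the translate
$\mathcal Z-\mathbf a(c)$ lies in $\mathcal Q^*$. Fubini's theorem now gives
$$|\mathcal Z|\,(2\Lambda^{-4})^{J+1}\leq|\mathcal Q^*|\,(C\delta')^{J+1},$$
which is the required bound.
\end{proof}

Let $\mathcal B_{h,J}$ be the event that, for some $\varkappa\in[1-2h,1]$, the
function $\fS$ has a global minimum $\xi^*$ with $\lmin\sH(\xi^*)\leq\delta$. Let
$\mathcal V$ be the volume of the set of points
$$(\varkappa,\xi_1,\ldots,\xi_J)\in[1-2h,1]\times[-1,2\pi n!+1]^J$$
at which $|\Phi|\leq\Lambda\delta$ and $|\lmin\sH|\leq\Lambda\delta$, the other
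coordinates $\xi_i$ being set to zero. By Lemma \ref{prob},
\begin{equation}\label{exp}
\mathbb E\,\mathcal V\leq C(\Lambda^5\delta)^{J+1}.
\end{equation}

Suppose that $\mathcal B_{h,J}$ occurs. By Proposition \ref{lattice}, we may assume
that $\xi^*\in[0,2\pi n!]^n$. Apply Proposition \ref{flat} in the first $J$
variables, using (b). It gives a segment of length $\delta^{3/4}$ through $\xi^*$ on
which $\Phi$ and $\lmin\sH$ are $O((E_J')^8\delta)$.

This bound survives three changes. By (b), we may move the point by $\delta$. By
(c), we may set $\xi_{J+1},\ldots,\xi_n$ to zero. By (a) and (\ref{der}), we may
move $\varkappa$ by $\delta$ within its interval, which has length $2h\gg\delta$.
Since $(E_J')^8=o(\Lambda)$, we conclude that
$$\mathcal V\geq c\,\delta^{3/4}\cdot\delta^{J-1}\cdot\delta=c\,\delta^{J+3/4}.$$
Markov's inequality and (\ref{exp}) give
$$\mathbb P(\mathcal B_{h,J})\leq C\Lambda^{5(n+1)}\delta^{1/4}=C\Lambda^{-n-1}
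\leq C\exp\big(-ch^{-1/(1+\tau)}\big).$$
This is summable over $h$ and the gap indices $J$. By the Borel--Cantelli lemma,
almost surely none of the events $\mathcal B_{h,J}$ occurs once $h$ is small enough.

Take such an $h$, any $\varkappa\in[1-2h,1]$, and a global minimum $\alpha^*$ of
$\fS$. Given $j$, let $J\geq j$ be the least gap index. Then
$E_J'\leq(1+\eta_1)^{n-1}E_j'$. We have $\sH(\alpha^*)\geq\delta\cdot{\rm id}$, and
$|\mathbf v_i|\leq C/h$ by Proposition \ref{lattice}. So on the span of
$\mathbf v_1,\ldots,\mathbf v_J$ the Hessian of $\fS$ in $\alpha$ is at least
$ch^2\delta e^{-E_J'}$. By the min-max principle, this also bounds its $j$th largest
eigenvalue from below. Theorem \ref{pot}(iv) yields
\begin{equation}\label{low}
\vartheta_j\geq h^C\exp\big(-(1+\eta_1)^nE_j'\big).
\end{equation}

Now $E_j'\leq E_j(\eps)$, and the powers of $h$ are $e^{o(E_j)}$. Moreover
(\ref{up}) holds for all $\rho'<\rho$ and $\sigma'<\sigma$, and $\fS[P]$ does not
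depend on these widths. So (\ref{up}) and (\ref{low}), with one fixed $\eta$, prove
(i). Under the hypothesis of (ii), $\eta_1=240(n+1)\eta$. Letting $\eta\to0$ along a
sequence proves (\ref{sharp}).\hfill$\Box$

\newsec{Proof of Theorem \ref{kam}}

We use Kolmogorov's scheme, as in \cite{Gr}, and check that $|\Omega|$ never enters
the estimates. Put $v=(y,x)$ and $\zeta=(I,v)$. On the domain $|\zeta|<r$,
$|\Im\phi|<\sigma'+r$, write
$$H={\rm const}+\Omega\cdot I+R+V,\qquad R=O(|\zeta|^2),\qquad
V=V_0(\phi)+V_1(\phi)\cdot I+V_2(\phi)\cdot v.$$
Initially $V=O(\mu)$ and $R=\frac12AI\cdot I+\Hs+O(\mu)$. The second relation will
persist. Thus the matrix $R''(\phi)=\partial_\zeta^2R|_{\zeta=0}$ is
${\rm diag}(A,D^2\Hs(O))+O(\mu)$.

We look for a Hamiltonian
$S=\xi\cdot\phi+S_0(\phi)+S_1(\phi)\cdot I+S_2(\phi)\cdot v$ such that
\begin{equation}\label{hom}
D_\Omega S_0=V_0-\langle V_0\rangle,\qquad
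D_\Omega(S_1,S_2)=(V_1,V_2)+R''\,(-\xi-DS_0,\ \mathbb JS_2).
\end{equation}
Here $D_\Omega=\Omega\cdot\partial_\phi$, and $\langle\cdot\rangle$ is the average.
The first equation is solved using (\ref{dio}).

The matrix $\mathcal A=D^2\Hs(O)\mathbb J$ is hyperbolic. The inverse of
$D_\Omega-\mathcal A$ is $f\mapsto\int_\R\Gamma(t)f(\phi-\Omega t)\,dt$, where
$\Gamma$ is the exponentially decaying Green function of $d/dt-\mathcal A$. This
inverse is bounded on every strip, independently of $\Omega$. So a Neumann series
gives $S_2$ as an affine function of $\xi$, with slope $O(\mu)$.

The average of the equation for $S_1$ is then a linear system for $\xi$, with the
invertible matrix $A+O(\mu)$. Once it is solved, (\ref{dio}) gives $S_1$ with zero
average. If the domain is reduced by $\delta$, the vector field $X_S$ is
$O(\delta^{-a}|V|)$, for some $a=a(n,\tau)$.

Write $\{f,S\}=df(X_S)$. The equations (\ref{hom}) say that
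$$\{\Omega\cdot I+R,S\}={\rm const}-V+R_+,$$
where $R_+$ is the part of $\{R,S\}$ of order at least two in $\zeta$. Let $\Psi^t$
be the flow of $S$. Taylor's formula gives
$$H\circ\Psi^1={\rm const}+\Omega\cdot I+R+R_+
+\int_0^1\{(1-t)R_++tV,\ S\}\circ\Psi^t\,dt.$$
After increasing $a$, the new $V$ is $O(\delta^{-a}|V|^2)$, and $R$ changes by
$O(\delta^{-a}|V|)$. These bounds do not contain $|\Omega|$.

Iterate with $\delta_j=2^{-j}\delta_0$ and a small fixed $\delta_0$. For small $\mu$
the scheme converges quadratically, to a symplectic map $\Psi={\rm id}+O(\mu)$ with
$H\circ\Psi={\rm const}+\Omega\cdot I+R_\infty$ and $R_\infty=O(|\zeta|^2)$. Every
step is holomorphic in $F$ and preserves reality. The embedding
$w(\theta)=\Psi(0,0,\theta,0)$ has the stated properties.

For uniqueness, write a second torus in the final coordinates as
$\zeta=\zeta(\theta)$, $\phi=\theta+\tilde\phi(\theta)$. Its invariance equations are
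$$D_\Omega I=O(|\zeta|^2),\qquad
D_\Omega v=\mathbb JD^2\Hs(O)v+O(\mu|\zeta|+|\zeta|^2),\qquad
D_\Omega\tilde\phi=AI+O(\mu|\zeta|+|\zeta|^2).$$
The first controls $I-\langle I\rangle$, the second controls $v$, and the average of
the third controls $\langle I\rangle$. If $|\cdot|_b$ is the sup-norm on
$|\Im\theta|<b$, they give
$|\zeta|_{b-\delta}\leq C\delta^{-a}|\zeta|_b^2+C\mu|\zeta|_{b-\delta}$. Absorb the
last term and iterate. For small $\zeta$ this forces $\zeta=0$, and then
$\tilde\phi$ is constant.\hfill$\Box$

\newsec{Appendix}

The first proposition uses Minkowski's second theorem \cite{Ca}: the volume of the
unit ball of a norm on $\R^n$, multiplied by the product of its successive minima on
$\Z^n$, lies between $2^n/n!$ and $2^n$. We use the notation of Sections 4 and 5.
The statement applies equally to $N$, with $h=\sqrt\eps$.

\begin{proposition}\label{lattice}
As $h\to0$,
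$$E_1'\geq ch^{-1/(1+\tau)},\qquad E_1'\cdots E_n'\asymp h^{-1},\qquad
E_n'\leq C/h,\qquad h|k_j|\to0.$$
For $k\in\Z^n$ one has $|k\cdot\mathbf v_i|\leq n!\,N'(k)/E_i'$, and
$k\cdot\mathbf v_i=0$ if $N'(k)<E_i'$. Moreover $|\mathbf v_i|\leq C/h$, and
functions on $\T^n$ have a period at most $2\pi n!$ in each $\xi_i$.
\end{proposition}
\begin{proof}
By (\ref{dio}), $N'(k)\geq c(|k|+h^{-1}|k|^{-\tau})$, which gives the first bound.
The unit ball of $N'$ has volume $\asymp h$, which gives the second. The coordinate
vectors have $N'\leq C/h$, which gives the third. If $n=1$, then $|k_1|=1$. If
$n\geq2$, then $|k_j|\leq CE_n'\leq C/(hE_1')$. In both cases $h|k_j|\to0$.

If $N'(k)<E_i'$, then $k$ lies in the span of $k_1,\ldots,k_{i-1}$, so
$k\cdot\mathbf v_i=0$. For any non-zero vectors $u_1,\ldots,u_n$, the unit ball
contains the convex hull of the points $\pm u_l/N'(u_l)$. By Minkowski's theorem,
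$$|\det(u_1,\ldots,u_n)|\leq n!\prod_lN'(u_l)/E_l'.$$
Hence $1\leq|\det(k_1,\ldots,k_n)|\leq n!$, and Cramer's rule gives the bound on
$k\cdot\mathbf v_i$. Taking for $k$ the coordinate vectors bounds $\mathbf v_i$.
Finally, $\det(k_1,\ldots,k_n)\,\mathbf v_i\in\Z^n$, which gives the period.
\end{proof}

The next proposition shows that an almost degenerate minimum remains almost
critical and almost degenerate along a comparatively long segment. The constant
does not depend on the anisotropy $\Delta$.

\begin{proposition}\label{flat}
Let $f\in C^4(\R^J)$ have a global minimum at $0$, and let $\Delta$ be a positive
diagonal matrix. Suppose that the first and second derivatives of $\Phi=\Delta Df$
and $\sH=\Delta^{1/2}D^2f\,\Delta^{1/2}$ have operator norms at most $L$, where
$L\geq1$. If $\lmin\sH(0)\leq\delta\leq(2L)^{-4}$, there is a Euclidean unit vector
$v$ such that
$$|\Phi(tv)|+|\lmin\sH(tv)|\leq CL^2\delta\qquad\mbox{for }|t|\leq\delta^{3/4},$$
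where $C$ is an absolute constant.
\end{proposition}
\begin{proof}
We have $\sH(0)\geq0$. Let $V$ be spanned by the eigenvectors of $\sH(0)$ with
eigenvalues at most $\delta^{1/2}$. Let $b$ be the norm of $\Delta^{1/2}|_V$, and put
$T=b^{-1}\Delta^{1/2}|_V$. Choose a unit vector $u_0\in V$ with $|Tu_0|=1$, and set
$v=Tu_0$.

For a unit vector $u\in V$, the function $g(t)=b^2(f(tTu)-f(0))$ is non-negative,
and $g''(t)=\sH(tTu)u\cdot u$. Thus $g(0)=g'(0)=0$, $g''(0)\leq\delta^{1/2}$ and
$|g''''|\leq L$. Taylor's formula at $t=\pm\delta^{1/4}$ gives
$|g'''(0)|\leq CL\delta^{1/4}$. Since $g'''(0)=b^2D^3f(0)(Tu,Tu,Tu)$, polarization
yields, for unit vectors $u,u'\in V$,
$$|\partial_v\sH(0)u\cdot u'|=b^2|D^3f(0)(Tu_0,Tu,Tu')|\leq CL\delta^{1/4}.$$

So for $|t|\leq\delta^{3/4}$ the matrix $\sH(tv)-\sH(0)$ has norm at most
$L\delta^{3/4}$, and its block on $V\times V$ has norm at most $CL\delta$. Testing on
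the lowest eigenvector of $\sH(0)$ gives $\lmin\sH(tv)\leq CL\delta$. For
$u=u_1+u_2$, with $u_1\in V$ and $u_2\perp V$,
$$\sH(tv)u\cdot u\geq-CL\delta|u_1|^2-2L\delta^{3/4}|u_1||u_2|
+\tfrac12\delta^{1/2}|u_2|^2\geq-CL^2\delta|u|^2.$$
Finally, $\Phi(0)=0$, and $\partial_v\Phi(0)=T\sH(0)u_0$ has norm at most
$\delta^{1/2}$. Hence $|\Phi(tv)|\leq\delta^{5/4}+L\delta^{3/2}$.
\end{proof}

The last proposition is a statement of Kupka--Smale type, proved by the usual
parametric transversality argument. It uses Bolotin's theorem \cite{Bo}, see also
\cite{Ra}: if the potential of a natural system on a torus attains its maximum at a
single non-degenerate point, the corresponding equilibrium has a non-contractible
homoclinic orbit.

\begin{proposition}\label{generic}
Let $U$ be real-analytic on $\T^d$, and let $W_0$ be as in Corollary \ref{cor}. For
almost every $W_0$, the potential $U+W_0$ attains its maximum at a single
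non-degenerate point, and all non-contractible homoclinic orbits to this point are
transverse. In particular, a transverse homoclinic orbit exists.
\end{proposition}
\begin{proof}
Write $U_a=U+W_0$, where $a$ is the sequence of random parameters. Trigonometric
polynomials of a fixed degree interpolate arbitrary $1$-jets at any two distinct
points. By Sard's theorem, $U_a$ is almost surely a Morse function with distinct
critical values. Its maximum point $x_a$ then depends smoothly on $a$, locally.

Fix $\ell\neq0$. For $x(t)=x_a+2\pi\ell\,(1+e^{-t})^{-1}+u(t)$, with $u$ in the
Sobolev space $H^2(\R)$, and for $b\in\R$, put
$$\mathcal G(u,b,a)=K^{-1}\ddot x+b\,\dot x+DU_a(x)\in L^2(\R).$$
At a zero of $\mathcal G$ the energy balance forces $b=0$. So the zeros are the
homoclinic orbits of class $\ell$. At such a zero,
$\mathcal J=\partial_u\mathcal G$ is a self-adjoint Fredholm operator, and
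transversality means that $\ker\mathcal J=\R\dot x$.

We claim that the differential of $\mathcal G$ is onto. Let $\zeta$ be orthogonal to
its range. Then $\zeta\in\ker\mathcal J$, $\zeta\perp\dot x$, and
$\int\zeta\cdot DG(x(t))\,dt=0$ for every trigonometric polynomial $G$ with
$DG(x_a)=0$. By density, the last relation holds for every smooth $G$ supported away
from $x_a$.

Since $\ell\neq0$, the first case of Lemma \ref{double} applies. So the curve $x(t)$
has a regular arc that it traverses only once, and that is isolated from the rest
of the curve. Taking $G$ supported near this arc and vanishing on it, we get
$\zeta=c(t)\dot x$ there. The Wronskian
$K^{-1}\dot\zeta\cdot\dot x-K^{-1}\zeta\cdot\ddot x$ is constant and vanishes at
infinity. On the arc it equals $\dot c\,K^{-1}\dot x\cdot\dot x$, so $c$ is constant.
Thus $\zeta=c\dot x$ everywhere, and $\zeta=0$. This proves the claim.

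Near each zero, therefore, $\mathcal G$ is a submersion in $(u,b)$ and finitely many
of the parameters. Countably many such neighbourhoods cover all the zeros. In each
of them, freeze the other parameters, and apply Sard's theorem to the projection of
the finite-dimensional manifold $\{\mathcal G=0\}$ to the free parameters. At a
regular value, ${\rm range}\,\mathcal J+\R\dot x=L^2$, which means that
$\ker\mathcal J=\R\dot x$. Fubini's theorem and a union over $\ell$ complete the
proof.
\end{proof}

\end{document}
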